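\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}
\usepackage[vmargin=1.5in,hmargin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Generic blowup and its profile in the nonconservative quadratic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how typical solutions of $iu_t=u_{xx}+u^2$ on the circle become singular. There is an open set of initial data in $H^3$ whose solutions blow up at a single point, at the rate $(T-t)^{-2}$, with the profile $-6/(x\pm i)^2$. This set is dense among all smooth data which blow up, with no assumption on size or symmetry. These solutions continue past their singularity in real time. Every smooth solution which cannot be perturbed into such a blowup is forward global, bounded in all Sobolev norms, and Lyapunov stable in $C^\infty$.
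\end{abstract}

\bigskip
\centerline{{\bf AMS subject classifications}}
\medskip
\centerline{35B44, 35Q55, 35B35, 35A20}

\section{Introduction}

This paper concerns the formation of singularities, and the long time behavior of solutions, for the periodic nonlinear Schr\"odinger equation
\begin{align}\label{eq:NLS}
\begin{dcases}
iu_t=u_{xx}+u^2, & t\geq 0,\ x\in\T=\R/2\pi\Z,\\
u(0)=u_0, & x\in\T .
\end{dcases}
\end{align}
The nonlinearity is holomorphic instead of gauge invariant, and there is no conserved mass or energy. Equation \eqref{eq:NLS} is the heat equation $u_s=u_{xx}+u^2$ in imaginary time, and it appears when one tries to pass around a parabolic blowup through the complex time plane \cite{Mas84,COS16,FS24}.

The simplest solutions are the spatially constant ones, $u=a/(1+iat)$. They blow up, at the self-similar rate $(T-t)^{-1}$, exactly when $a$ lies on the positive imaginary axis. Adding any nonzero real constant to the data destroys this blowup. Jaquette, Lessard and Takayasu \cite{JLT22} showed that an open set of nearly constant data gives global solutions which decay to zero. Jaquette \cite{Jaq21} then showed that \eqref{eq:NLS} is solvable by quadrature on the space of non-negative Fourier modes, where he found both periodic orbits and singular solutions. For instance, the solution with $u_0=Ae^{ix}$ is periodic if $|A|\leq3$ and blows up if $|A|\geq6$.

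The proof of blowup in \cite{Jaq21} is by contradiction and does not describe the singularity. That paper suggests that blowup occurs at a single point. It asks whether blowup survives perturbations which leave the integrable subspace, whether the periodic orbits are stable, and more generally which solutions are global. The later numerical study \cite{Jaq24} observed concentration at the blowup time, but was not able to identify a scaling law. To our knowledge, the literature contains neither an open set of blowup data for \eqref{eq:NLS} nor the blowup profile of a nonconstant solution.

We address these questions for generic smooth data of arbitrary size. To fix notation, let $H^s=H^s(\T,\C)$, and let $A_s$ be the weighted Wiener algebra of \cite{Jaq21}, with norm $\sum_n(1+|n|)^s|\hat u(n)|$. We write $T(u_0)\in(0,\infty]$ for the forward lifespan and $\Phi_t(u_0)=u(t)$ for the flow. The space $C^\infty=C^\infty(\T,\C)$ carries its usual Fr\'echet topology. Our main result is the following.

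\begin{theorem}\label{thm:Blowup}
There is an open set $\cP\subseteq H^3$ with the following properties.
\begin{enumerate}[(a)]
\item If $u_0\in\cP$ then $T=T(u_0)<\infty$, and there exist $x_*\in\T$, $c\in\C\setminus\R$ and $C>0$ such that
\begin{equation}\label{eq:Profile}
\left|u(t,x)+\frac{6}{z^2}\right|\leq\frac{C}{|z|},\qquad z=x-x_*+c\,(T-t),
\end{equation}
for $0\leq t<T$ and $|x-x_*|\leq\pi$. The parameters $T,x_*,c$ depend continuously on $u_0\in\cP$.
\item Every $u_0\in C^\infty$ with $T(u_0)<\infty$ is the limit in $C^\infty$ of smooth data in $\cP$ whose blowup times converge to $T(u_0)$.
\item In each of the spaces $H^s$ and $A_s$ with $s\geq3$, the data which blow up and do not belong to $\cP$ form a meagre set.
\end{enumerate}
\end{theorem}

Thus in a typical blowup a complex singularity, to leading order a double pole, strikes the real axis with velocity $c$. If $\lambda=|\Im c|\,(T-t)$, then \eqref{eq:Profile} gives
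\[
\lambda^2u\big(t,\,x_*-(T-t)\Re c+\lambda\xi\big)\to\frac{-6}{(\xi\pm i)^2},\qquad
\|u(t)\|_{L^\infty}\sim\frac{6}{\lambda^{2}},\qquad
\|u(t)\|_{L^2}^2\sim\frac{18\pi}{\lambda^{3}} .
\]
The profile is a stationary solution on the line, and the blowup is of type II: it is faster than the self-similar rate. In particular, every smooth self-similar blowup is unstable. The generic singularity is also an isolated point of space-time, and no detour through complex time is needed to get past it.

\begin{theorem}\label{thm:Continuation}
If $u_0\in\cP$, then for some $\eta>0$ the solution extends to a function which is continuous on $([0,T+\eta]\times\T)\setminus\{(T,x_*)\}$, solves the equation in $C((T,T+\eta],H^3)$, and satisfies \eqref{eq:Profile} on both sides of $T$. The extension is unique among regular continuations, in the sense of Definition \ref{def:Regular}.
\end{theorem}

The next theorem describes the data which cannot be approximated from $\cP$.

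\begin{theorem}\label{thm:Dichotomy}
For every $u_0\in C^\infty$ exactly one of the following holds.
\begin{enumerate}[(a)]
\item The function $u_0$ is a limit in $C^\infty$ of smooth data in $\cP$.
\item For every $k$ there exist $m$, $C$ and a ball in $H^m$ centered at $u_0$ such that all $v_0,w_0$ in this ball have forward global solutions, and
\[
\sup_{t\geq0}\|\Phi_t(v_0)\|_{C^k}\leq C,\qquad
\sup_{t\geq0}\|\Phi_t(v_0)-\Phi_t(w_0)\|_{C^k}\leq C\|v_0-w_0\|_{H^m}.
\]
\end{enumerate}
Hence, for an open and dense set of data in $C^\infty$, the solution either blows up as in \eqref{eq:Profile}, or is global, bounded and Lyapunov stable in $C^\infty$.
\end{theorem}

Both alternatives occur, the second by \cite{JLT22}. The theorem confines unbounded growth of Sobolev norms in infinite time, as well as every other kind of blowup, to a closed nowhere dense subset of $C^\infty$. For the integrable subspace we obtain the following.

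\begin{corollary}\label{cor:Integrable}
\begin{enumerate}[(a)]
\item Consider the smooth data supported on non-negative Fourier modes which blow up. Each element of a relatively open and dense subset has a neighborhood in the whole space $H^3$ consisting of data which blow up. The same holds for strictly positive modes.
\item Let $s\geq0$. Every $u_0\in A_s$ supported on strictly positive modes is a limit in $A_s$ of smooth data in $\cP$. In particular, this applies to the zero solution and to all the periodic orbits of \eqref{eq:NLS} found in \cite{Jaq21}.
\end{enumerate}
\end{corollary}

The local form of the singularity is a familiar one. Expansions about a movable pole go back to Weiss, Tabor and Carnevale \cite{WTC83}. Convergent singular solutions were constructed by Kichenassamy and Littman \cite{KL93} and by Kobayashi \cite{Kob98}, who also studied when a holomorphic solution extends across a non-characteristic hypersurface. For the stability of such patterns in wave equations see \cite{Kic00}. For the quadratic heat equation, Fasondini, King and Weideman \cite{FKW23} computed the formal expansion $-6/z^2+\cdots$, which contains a term $z^4\log z$, and tracked these singularities numerically. Blowup by a pole crossing the real axis is known for complex solutions of integrable equations such as mKdV \cite{BVW13,AM15}. Our task is different in two respects. We must show that the pole is stable under perturbations which are not analytic, with neither integrability nor finite speed of propagation available. We must also find such a pole next to an arbitrary blowup solution, about which nothing is assumed.

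Several questions remain open. We do not reach the space $A_0$ in the stability statement, and we do not decide whether the particular data $Ae^{ix}$ belong to $\cP$. Our perturbations are complex valued, so the conjectures on real data in \cite{COS16,Jaq24} are not addressed.

The paper is organized in three parts. In Section \ref{sec:Stability} we introduce variables which remain bounded at the pole, and prove Theorem \ref{thm:Blowup}(a) and Theorem \ref{thm:Continuation}. In Section \ref{sec:Analytic} we show that a nonconstant holomorphic solution which blows up has arbitrarily small complex translates which blow up through poles. In Section \ref{sec:Smooth} we pass from analytic to smooth data by means of the heat flow, and complete the proofs.

\section{Desingularization and Stability}\label{sec:Stability}

We use the following standard facts. Equation \eqref{eq:NLS} is locally wellposed in both time directions in $H^m$ for $m\geq1$, and the lifespan does not depend on $m$. The set $\{u_0:T(u_0)>t\}$ is open, and $\Phi_t$ is holomorphic on it. Finally,
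\begin{equation}\label{eq:H1}
\|u(t)\|_{H^1}\leq\|u_0\|_{H^1}\exp\Big(2\int_0^t\|u(t')\|_{L^\infty}\,dt'\Big),
\end{equation}
so a solution continues as long as it stays bounded.

Let $L=i\partial_t-\partial_x^2$. On an interval where $u\neq0$ we choose a continuous function $\phi$ with $u=-6/\phi^2$, and define $F,G,K$ successively by
\begin{equation}\label{eq:Variables}
\phi_x=1+\phi F,\qquad F_x=\tfrac34F^2+\phi G,\qquad G_x=4FG-\tfrac{45}{64}F^4+\phi K .
\end{equation}
These substitutions imitate the ones which regularize the poles of the Painlev\'e equations \cite{Oka79}. They are also a nonlinear version of the three Darboux transformations which remove the potential $12/x^2$.

\begin{definition}\label{def:Pole}
A solution $u\in C([0,T),H^3)$ with $T<\infty$ has a \emph{pole blowup} at the points $x_1,\dots,x_n$, $n\geq1$, if it is bounded in $H^3$ outside every neighborhood of these points, and if for each $j$ there are $t_0<T$, a closed interval $I_j$ centered at $x_j$, and $\phi\in C^1([t_0,T]\times I_j)$ such that
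\begin{enumerate}[(i)]
\item $u=-6/\phi^2$ for $t<T$, $\phi(T,x_j)=0$, and $c_j:=-\phi_t(T,x_j)$ is not real;
\item $F$ and $G$ are bounded on $[t_0,T)\times I_j$, and $K(t)$ is bounded in $L^2(I_j)$.
\end{enumerate}
We define $\cP$ to be the set of data whose solution has a pole blowup at exactly one point.
\end{definition}

\begin{lemma}\label{lem:Identities}
There are polynomials $P_0,P_1$ in $\phi,F,G$ such that
\begin{equation}\label{eq:K}
LK=\phi^{-1}(P_1K+P_0).
\end{equation}
Moreover, with $R=\frac{25}{4}F^2G+\frac32\phi G^2-\frac{45}{16}\phi F^3G-\frac{225}{64}F^5$, we have
\begin{align}
i\phi_t&=\phi F_x-(5+2\phi F)F=-5F-\tfrac54\phi F^2+\phi^2G,\label{eq:phit}\\
iF_t&=\phi G_x-(3+\tfrac32\phi F)G-\tfrac{15}{8}F^3,\label{eq:Ft}\\
iG_t&=\phi K_x-(1-3\phi F)K+R.\label{eq:Gt}
\end{align}
\end{lemma}

\begin{proof}
The equation $Lu=u^2$ becomes
\[
L\phi=3(1-\phi_x^2)/\phi=-6F-3\phi F^2 .
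\]
We apply $L$ to each relation in \eqref{eq:Variables}, using $L(ab)=aLb+bLa-2a_xb_x$. The first gives
\[
\phi LF=\partial_xL\phi-FL\phi+2\phi_xF_x=3F^2-4F_x-4\phi FF_x ,
\]
so that $LF=-4\phi_xG-3F^3$. The second gives
\begin{align*}
\phi LG&=\partial_xLF-\tfrac32FLF+\tfrac32F_x^2-GL\phi+2\phi_xG_x\\
&=-2G_x+8FG-\tfrac{45}{32}F^4-\phi\big(2FG_x+\tfrac{19}{4}F^2G+\tfrac52\phi G^2\big),
\end{align*}
so that $LG=-2\phi_xK-\frac{51}{4}F^2G-\frac52\phi G^2+\frac{45}{32}F^5$. The third gives
\[
\phi LK=\partial_xLG-L\big(4FG-\tfrac{45}{64}F^4\big)-KL\phi+2\phi_xK_x .
\]
The two terms containing $K_x$ cancel. By \eqref{eq:Variables} and the formulas above, what is left is affine in $K$, with coefficients polynomial in $\phi,F,G$. This is \eqref{eq:K}. Equations \eqref{eq:phit}--\eqref{eq:Gt} follow by adding $\phi_{xx}$, $F_{xx}$, $G_{xx}$, computed from \eqref{eq:Variables}, to $L\phi$, $LF$, $LG$. For solutions in $H^3$ the identities hold in the sense of distributions, by approximation with smooth solutions.
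\end{proof}

The gain is that the potential in \eqref{eq:K} has size $1/|\phi|$, whereas the potential $2u$ of the linearized equation has the critical size $1/|\phi|^2$. We now patch the new variables to the old ones.

A \emph{frame} consists of disjoint closed intervals $I_1,\dots,I_n\subset\T$ and non-real numbers $c_1,\dots,c_n$. Let $I=\bigcup I_j$, and let $I'$ be the union of the concentric intervals of half the length. Fix a smooth cutoff $\chi$ which equals $1$ near $I'$ and is supported in the interior of $I$. Fix also $\eps_0>0$, depending only on the $c_j$, such that
\begin{equation}\label{eq:eps0}
|\xi-c_j\tau|\geq4\eps_0(|\tau|+|\xi|)\qquad\text{for all }\tau,\xi\in\R .
\end{equation}
For a solution with no zeros on $I$, the \emph{basic functions} are $\phi,F,G$ on $I$, and $u,u_x,u_{xx}$ on $\T\setminus I'$. Let $Y(t)$ be the largest of their supremum norms, and define
\[
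W=12\chi K+(1-\chi)u_{xxx},\qquad
D(t)=\max_j\sup_{I_j}\big(|\phi_t+c_j|+|\phi_x-1|\big).
\]
We call a coefficient \emph{tame} if, for $Y\leq M$, it is a bounded and Lipschitz function of the values of the basic functions, with constants depending only on $M$ and the frame.

\begin{lemma}\label{lem:Structure}
\begin{enumerate}[(a)]
\item We have $LW=V_1W+V_0$, where $\phi V_0,\phi V_1$ are tame on $I'$, and $V_0,V_1$ are tame on $\T\setminus I'$.
\item Each basic function $f$ satisfies $f_x=g_0$ and $f_t=\partial_xg_1+g_2$, where the $g_l$ are affine in $W$ with tame coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA$ be the ring of polynomials in $\phi,1/\phi,F$. Differentiating $u=-6/\phi^2$ with the help of \eqref{eq:Variables} gives $u_x\in\cA$ and $u_{xx}\in12G/\phi+\cA$. Differentiating once more gives $E:=12K-u_{xxx}=a+bG$ with $a,b\in\cA$. We have
\[
LE=La+GLb+bLG-2b_xG_x .
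\]
By the proof of Lemma \ref{lem:Identities}, both $LE$ and $E_x$ are therefore affine in $K$, with coefficients polynomial in $\phi,1/\phi,F,G$. These coefficients are tame on $I\setminus I'$, because $|\phi|^2\geq6/M$ there. Now
\[
W=u_{xxx}+\chi E=12K-(1-\chi)E,\qquad Lu_{xxx}=2uu_{xxx}+6u_xu_{xx}.
\]
This proves (a) off $I'$, and near $I'$ part (a) is \eqref{eq:K}. It also shows that $K$ on $I$, and $u_{xxx}$ off $I'$, are affine in $W$ with tame coefficients. Part (b) then follows from \eqref{eq:NLS}, \eqref{eq:Variables} and \eqref{eq:phit}--\eqref{eq:Gt}, after writing $\phi K_x=(\phi K)_x-\phi_xK$.
\end{proof}

Part (b) will be used through the following observation. If $f_x=g_0$ and $f_t=\partial_xg_1+g_2$ on an interval, and $\|g_l(t)\|_{L^2}\leq B$ for all $t$, then
\begin{equation}\label{eq:Holder}
|f(t,x)-f(t',x')|\leq CB\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)\qquad\text{for }|t-t'|\leq1 .
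\end{equation}
Indeed, an average of $f$ against a bump function of width $h$ differs from the nearby values of $f$ by $O(Bh^{1/2})$, and its time derivative is $O(Bh^{-3/2})$. One then takes $h$ comparable to $|t-t'|^{1/2}$.

The singular potential is controlled by a short time form of the $L^4$ estimate of Zygmund and Bourgain \cite{Zyg74,Bou93}.

\begin{lemma}\label{lem:Strichartz}
Let $J=[t_0,t_1]$ have length at most $\eta\leq1$, let $(t_*,x_*)\in J\times\T$, and put $\rho=|t-t_*|+\operatorname{dist}(x,x_*)$. If $w\in C(J,L^2)$ and $Lw\in L^1(J,L^2)$, then
\[
\|w/\rho\|_{L^1(J,L^2)}\leq C\eta^{1/8}\big(\|w(t_0)\|_{L^2}+\|Lw\|_{L^1(J,L^2)}\big).
\]
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, it suffices to treat $w=\sum f_ne^{i(nx+n^2t)}$ with $\sum|f_n|^2=1$. The $k$th Fourier coefficient of $|w|^2$ is $b_k(t)=e^{ik^2t}\sum_nf_{n+k}\bar f_ne^{2inkt}$. On a time interval $J'$ of length $h\leq1$ we have $\int_{J'}|b_k|^2\leq h$. For $k\neq0$, Parseval's identity in $t$ also gives
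\[
\int_{J'}|b_k|^2\leq\Big(h+\frac{\pi}{|k|}\Big)\sum_n|f_{n+k}f_n|^2 .
\]
We use the first bound for $|k|\leq h^{-1/2}$ and the second otherwise. Summing yields $\|w\|_{L^4(J'\times\T)}\leq Ch^{1/8}$.

Since $\|1/\rho(t)\|_{L^4}\leq C|t-t_*|^{-3/4}$, the function $1/\rho$ is bounded in $L^{4/3}_tL^4_x$ on $\{h\leq|t-t_*|\leq2h\}$, uniformly in $h$. By H\"older's inequality this region contributes at most $Ch^{1/8}$. The lemma follows by summing over $h=2^{-l}\eta$, $l\geq1$.
\end{proof}

We can now prove an a priori estimate whose time of validity does not depend on how close $\phi$ is to vanishing.

\begin{proposition}\label{prop:Apriori}
Fix a frame, $M>0$ and $0<\eps\leq\eps_0$. There exist $\eta,C>0$ with the following property. Let $u$ be an $H^3$ solution on a maximal interval $[t_0,T)$, and suppose that
\[
Y(t_0)+\|W(t_0)\|_{L^2}\leq M,\qquad D(t_0)\leq\eps .
\]
Then for all $t\in[t_0,t_0+\eta]$ with $t<T$, the solution has no zeros on $I$, and
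\[
Y(t)+\|W(t)\|_{L^2}\leq C,\qquad D(t)\leq2\eps .
\]
The basic functions, and $\phi_t$ and $\phi_x$, are H\"older continuous in $(t,x)$ with exponent $1/4$ and constant $C$. If $T\leq t_0+\eta$, then $u$ has a pole blowup at the zeros of $\phi(T,\cdot)$, and there is at most one such zero in each $I_j$.
\end{proposition}

\begin{proof}
Suppose that $Y\leq M+1$ and $D\leq2\eps$ on $J=[t_0,t_1]$, where $t_1<T$ and $t_1\leq t_0+\eta$. Constants below depend only on $M$ and the frame. By \eqref{eq:eps0}, on the rectangle $J\times I_j$ we have
\begin{equation}\label{eq:BiLip}
|\phi(t,x)-\phi(t',x')|\geq2\eps_0(|t-t'|+|x-x'|).
\end{equation}
Choose a point of this rectangle at which $|\phi|$ is smallest, and let $\rho_j$ be the distance to it, as in Lemma \ref{lem:Strichartz}. Then \eqref{eq:BiLip} gives $|\phi|\geq\eps_0\rho_j$ on the rectangle. By Lemma \ref{lem:Structure}(a),
\[
|LW|\leq C(1+|W|)\sum_j\rho_j^{-1}.
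\]
The norm $\|LW\|_{L^1(J,L^2)}$ is finite because $t_1<T$. Lemma \ref{lem:Strichartz}, applied to $W$ and to the constant $1$, gives
\begin{equation}\label{eq:Absorb}
\|LW\|_{L^1(J,L^2)}\leq C\eta^{1/8}\big(1+\|W(t_0)\|_{L^2}+\|LW\|_{L^1(J,L^2)}\big).
\end{equation}
If $\eta$ is small, the left side is thus at most $1$, and $\|W\|_{L^2}\leq M+1$ on $J$.

By Lemma \ref{lem:Structure}(b) and \eqref{eq:Holder}, the basic functions are uniformly H\"older continuous. So are $\phi_t$ and $\phi_x$, which are polynomials in $\phi,F,G$. Hence $Y\leq M+C\eta^{1/4}$ and $D\leq\eps+C\eta^{1/4}$ on $J$. For small $\eta$ this improves on the assumed bounds. The bound on $\phi$ keeps $u$ away from zero on $I$, so the estimates follow by continuity.

If $T\leq t_0+\eta$, then $\phi$ extends to a $C^1$ function up to time $T$. It must vanish somewhere at that time, since otherwise $u$ would be bounded. The zeros lie in $I'$, and by \eqref{eq:BiLip} there is at most one in each $I_j$. At a zero $\phi_t$ is not real, because $|\phi_t+c_j|\leq2\eps_0$ and $|\Im c_j|\geq4\eps_0$. Away from the zeros, the bounds on $Y$ and $W$ control $u$ in $H^3$. This verifies Definition \ref{def:Pole}.
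\end{proof}

To produce zeros of $\phi$ we use a winding number argument. Let $\ell:\R^2\to\C$ be a real affine bijection which vanishes at the center of a square. If $\phi$ is continuous on the square and $|\phi-\ell|<|\ell|$ on its boundary, then $\phi$ has a zero in the square.

\begin{proposition}\label{prop:Open}
For each $n$, the data whose solution has a pole blowup at no more than $n$ points form an open subset of $H^3$.
\end{proposition}

\begin{proof}
Let $u$ have a pole blowup at time $T$, with points $x_j$ and velocities $c_j$. Fix $\eps\leq\eps_0/2$. Since $F$ is bounded, $\phi_x(T,x_j)=1$. We may therefore choose intervals $I_j$ centered at the $x_j$, and a number $M$, such that $D\leq\eps/2$ and $Y+\|W\|_{L^2}\leq M-1$ for all $t$ close to $T$. Take $\eta$ from Proposition \ref{prop:Apriori}. Let $h\leq\eta/2$ be small, and put $t_0=T-h$ and $z_1=x-x_1+c_1(T-t)$.

At the point $(t_0,x_1)$ we have $|\phi-z_1|\leq\eps h/2$. Let $v$ be a solution whose data is sufficiently close to $u_0$ in $H^3$, and write $\phi^v$ for its variable $\phi$. Then $v$ satisfies the hypotheses of Proposition \ref{prop:Apriori} at time $t_0$, and $|\phi^v-z_1|\leq\eps h$ at $(t_0,x_1)$.

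Suppose that $T(v_0)>T+h$. On the square $|t-T|\leq h$, $|x-x_1|\leq h$, the bound $D\leq2\eps$ gives $|\phi^v-z_1|\leq7\eps h$. On its boundary $|z_1|\geq4\eps_0h>7\eps h$. So $\phi^v$ has a zero, which is impossible while $v$ exists. Hence $T-h<T(v_0)\leq T+h$, and Proposition \ref{prop:Apriori} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Blowup} (a)]
The set $\cP$ is open by Proposition \ref{prop:Open}. In that proof the blowup time of $v$ is within $h$ of $T$, its blowup point lies in $I_1$, and its velocity is within $2\eps$ of $c_1$. Since $\eps$, $I_1$ and $h$ can be taken arbitrarily small, the parameters are continuous.

To prove \eqref{eq:Profile}, fix $(t,x)$ with $\rho=|t-T|+|x-x_*|$ small. The function $F_x$ is bounded, and $iF_t=\phi^2K+O(1)$ by \eqref{eq:Ft}. Between the times $t$ and $T$ we have $\phi=O(\rho)$ on $[x_*-\rho,x_*+\rho]$. The average of $F$ over this interval therefore has a bounded time derivative. It follows that $F(t,x)=F(T,x_*)+O(\rho)$.

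By \eqref{eq:Variables} and \eqref{eq:phit} we get $\phi_x=1+O(\rho)$ and $\phi_t=-c+O(\rho)$, and so $\phi=z+O(\rho^2)$. As $|z|$ is comparable to $\rho$, this proves \eqref{eq:Profile} near $(T,x_*)$. Elsewhere $u$ is bounded.
\end{proof}

For $u_0\in\cP$, fix a frame with one interval as in the proof of Proposition \ref{prop:Open}.

\begin{definition}\label{def:Regular}
A solution in $C((T,T+\eta],H^3)$ is a \emph{regular continuation} of $u$ if $Y+\|W\|_{L^2}$ is defined and bounded as $t\downarrow T$, and the basic functions have the same limits as $t\downarrow T$ and as $t\uparrow T$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:Continuation}]
We divide the proof into two parts.

\textbf{Existence.} At time $T$ the functions $\phi,F,G$ solve the system of ordinary differential equations \eqref{eq:Variables} on $I$, where $K\in L^2(I)$ is a weak limit of $K(t)$. For small $d>0$, solve the same system with the same $K$, $F(x_*)$ and $G(x_*)$, but with $\phi(x_*)=-cd$. Call the solution $(\phi^d,F^d,G^d)$. As $d\to0$ it converges to $(\phi,F,G)(T)$ in $H^3\times H^2\times H^1$. For small $d$ we have $|\phi^d_x-1|\leq\eps$, so $\phi^d$ has no zeros by \eqref{eq:eps0}.

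Let $u^d$ be the solution of \eqref{eq:NLS} with
\[
u^d(T)=-6\chi/(\phi^d)^2+(1-\chi)u(T)\in H^3 .
\]
These data satisfy the hypotheses of Proposition \ref{prop:Apriori} uniformly in $d$. As long as the solution exists in $[T,T+\eta]$, the bound $D\leq2\eps$ and \eqref{eq:eps0} show that its variable $\phi$ satisfies
\[
|\phi(t,x)|\geq2\eps_0(t-T+d+|x-x_*|).
\]
Hence $u^d$ exists on all of $[T,T+\eta]$. By the Arzel\`a--Ascoli theorem, the basic functions converge uniformly along a sequence $d\to0$. The limit solves the equation and is bounded in $H^3$ on compact subsets of $(T,T+\eta]$. By local wellposedness it belongs to $C((T,T+\eta],H^3)$. It inherits the bounds on $Y$ and $W$, so it is a regular continuation, and the proof of \eqref{eq:Profile} applies to it.

\textbf{Uniqueness.} Consider two regular continuations on $J=[T,T+\eta]$ with $\eta$ small, and put $\rho=t-T+\operatorname{dist}(x,x_*)$. By \eqref{eq:Holder} both satisfy \eqref{eq:BiLip}, so $|\phi|\geq2\eps_0\rho$. Apply \eqref{eq:Absorb} on $[t_0,T+\eta]$ and let $t_0\downarrow T$. This shows that $LW$ and $W/\rho$ belong to $L^1(J,L^2)$. Thus $W\in C(J,L^2)$, and $W(T)$ is determined by the basic functions at time $T$.

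Let $\delta$ denote the difference between the two continuations, and let $N$ be the supremum of $|\delta f|$ over all basic functions $f$ and all $t\in J$. By \eqref{eq:phit}, $|\delta\phi|\leq CN(t-T)$, and so $|\delta(1/\phi)|\leq CN/\rho$. Lemma \ref{lem:Structure}(a) gives
\[
|L\,\delta W|\leq C\big(|\delta W|+N+N|W|\big)/\rho,\qquad\delta W(T)=0 .
\]
For small $\eta$, Lemma \ref{lem:Strichartz} yields $\|\delta W\|_{L^\infty(J,L^2)}\leq CN$. By Lemma \ref{lem:Structure}(b) we may then apply \eqref{eq:Holder} to each $\delta f$ with $B=CN$. We obtain $N\leq C\eta^{1/4}N$, and so $N=0$ if $\eta$ is small. At later times the usual uniqueness in $H^3$ applies.
\end{proof}

\section{Solutions with analytic initial data}\label{sec:Analytic}

From now on $t$ and $x$ may be complex. Holomorphic solutions obey a universal bound, which plays the role that Keller--Osserman type estimates play for positive solutions of parabolic equations, cf.\ \cite{PQS07}.

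\begin{lemma}\label{lem:Universal}
If $u$ is a holomorphic solution of $iu_t=u_{xx}+u^2$ on $\{|t-t_0|<r^2,\ |x-x_0|<r\}$, then $|u(t_0,x_0)|\leq40/r^2$.
\end{lemma}

\begin{proof}
By shrinking $r$, translating and scaling, we may assume that $u$ is holomorphic near the closed unit polydisc. Let $d=1-\max(|t|,|x|)$, and let $M$ be the maximum of $d^2|u|$. On the polydisc of radius $d/2$ about a maximum point we have $|u|\leq4M/d^2$. At that point Cauchy's estimates give
\[
M^2/d^4=|u|^2\leq|u_t|+|u_{xx}|\leq8M/d^3+32M/d^4 .
\]
Hence $M\leq40$.
\end{proof}

We say that $u_0$ is \emph{space-time analytic} if it is the value at $t=0$ of a solution $u$ which is holomorphic in a complex neighborhood of $\{0\}\times\T$. For small real $s,y$, let $T(s,y)$ be the lifespan of the data $u(is,\cdot+iy)$. This function is lower semicontinuous, and these data tend to $u_0$ in $C^\infty$ as $(s,y)\to0$. The formula
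\begin{equation}\label{eq:Extension}
u(t+is,x+iy)=\Phi_t\big(u(is,\cdot+iy)\big)(x),\qquad0\leq t<T(s,y),\quad x\in\T,
\end{equation}
extends $u$ holomorphically. Indeed, by uniqueness and translation invariance it can be written locally as $u(t_0+\theta,\zeta)=\Phi_{t_0}(u(\theta,\cdot+\zeta))(0)$, with $t_0$ real and fixed and $\theta,\zeta$ complex, and $\Phi_{t_0}$ is holomorphic.

We first find a point where this domain can be touched from inside by a smooth non-characteristic hypersurface.

\begin{lemma}\label{lem:Touching}
Let $u_0$ be nonconstant and space-time analytic, with $T(u_0)<T_1<\infty$. Then there are $(s_*,y_*)$ arbitrarily close to $0$ with $T_*=T(s_*,y_*)<T_1$ and with the following property. After a possible reflection $x\mapsto-x$, the solution $u(T_*+is_*+t,x+iy_*)$ is holomorphic on
\begin{equation}\label{eq:Omega}
\Omega=\big\{|t|<r,\ |\Im x|<r,\ \Im(x-ct)>\Lambda\big(|t|^2+(\Im x)^2\big)\big\}
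\end{equation}
for some $r,\Lambda>0$ and some $c$ with $\Im c>0$.
\end{lemma}

\begin{proof}
Consider $\tilde T=\min(T,T_1)$ on a small square $|s|,|y|<\delta$.

\textbf{The function $\tilde T$ depends on $y$.} Suppose that it does not. For large $\Lambda$, the function $\tilde T+\Lambda s^2$ attains its minimum at an interior point $s_0$, with $T_0=\tilde T(s_0)<T_1$. Thus $T(s,y)\geq T_0-C|s-s_0|$ near $s_0$, for all $|y|<\delta$. Translate so that $s_0=0$.

For real $t$ slightly less than $T_0$, the solution is holomorphic on a disc about $t$ of radius comparable to $T_0-t$, times the strip $|\Im x|<\delta$. By Lemma \ref{lem:Universal} and Cauchy's estimates, $u$, $u_x$ and $u_{xx}$ are $O(1/(T_0-t))$ on a smaller strip. With $\sigma=-\log(T_0-t)$, the bounded function $v=(T_0-t)u$ therefore satisfies
\[
v_\sigma=-v-iv^2+O(e^{-\sigma}).
\]
Fix $x$. If $|v|\leq1/2$ at a sufficiently late time, then this inequality persists and $v\to0$. Otherwise $w=1/v$ is eventually bounded and solves $w_\sigma=w+i+O(e^{-\sigma})$, which forces $w\to-i$ and $v\to i$. By Vitali's theorem the convergence is locally uniform in $x$ and the limit is holomorphic. So the limit is identically $0$ or identically $i$.

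If the limit is $0$, then \eqref{eq:H1} gives $\|u\|_{L^\infty}\leq C(T_0-t)^{-1/2}$. A second use of \eqref{eq:H1} shows that $u$ does not blow up at $T_0$, which is a contradiction. If the limit is $i$, then for $t$ near $T_0$,
\[
\frac{d}{dt}\|u_x\|_{L^2}^2=4\int_\T(\Im u)|u_x|^2\geq\frac{3}{T_0-t}\|u_x\|_{L^2}^2 .
\]
This is compatible with $u_x=O(1/(T_0-t))$ only if $u_x\equiv0$. By analytic continuation $u_0$ is then constant, which is again a contradiction.

\textbf{The touching point.} After a reflection, we may now assume that $\tilde T(s_1,y_2)-\tilde T(s_1,y_1)=3\gamma>0$ for some $s_1$ and $y_1<y_2$. Choose $y_0\in(-\delta,y_1)$, and a smooth function $g$ with
\[
g'>0,\qquad g(y_0)<-T_1,\qquad g(y_1)=0,\qquad g(y_2)=\gamma .
\]
By lower semicontinuity there is a small $\delta'$ such that $\tilde T(s,y_2)>\tilde T(s_1,y_1)+2\gamma$ for $|s-s_1|\leq\delta'$. Consider $\tilde T+\Lambda(s-s_1)^2-g(y)$ on the rectangle $|s-s_1|\leq\delta'$, $y_0\leq y\leq y_2$. For large $\Lambda$ this function is greater on the boundary than at $(s_1,y_1)$. It thus has an interior minimum $(s_*,y_*)$, where $\tilde T\leq\tilde T(s_1,y_1)+\gamma<T_1$.

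For small $s,y$ we obtain
\[
T(s_*+s,y_*+y)\geq T_*+\alpha s+\beta y-C(s^2+y^2),\qquad\alpha\in\R,\quad\beta=g'(y_*)>0 .
\]
By \eqref{eq:Extension}, this gives \eqref{eq:Omega} with $c=(i-\alpha)/\beta$ and a new value of $\Lambda$.
\end{proof}

We now identify the singularities at the touching point. Given $x_*\in\R$, put
\[
z=x-x_*-ct,\qquad\rho=|t|+|x-x_*|,\qquad\Gamma=\{(t,x):t\in(-\infty,0],\ \Im x\geq0\}.
\]
Let $\Gamma_\kappa$ be the set of points within distance less than $\kappa\rho(P)$ of some $P\in\Gamma$ with $0<\rho(P)<\kappa$, where distance is measured in the norm $|t|+|x|$. For small $\kappa$, the quantities $|z|$ and $\rho$ are comparable on $\Gamma_\kappa$.

\begin{proposition}\label{prop:Poles}
Let $u$ be a solution, $2\pi$-periodic in $x$, which is holomorphic on the set $\Omega$ in \eqref{eq:Omega} and blows up on $\T$ as $t\uparrow0$. Then $u$ extends holomorphically across all but finitely many points $(0,x_*)$, $x_*\in\T$. At each of the remaining points it extends to some $\Gamma_\kappa$, on which, as $\rho\to0$,
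\begin{equation}\label{eq:ConeBounds}
\phi=z+o(\rho),\qquad F=O(1),\qquad G=O(1),\qquad K=O(\rho^{-1/4}).
\end{equation}
In particular, $u$ has a pole blowup, and all the velocities are equal to $c$.
\end{proposition}

\begin{proof}
Shrink $r$ so that $\Lambda r<1/2$. Then a vertical line, meaning one on which $t$ and $\Re x$ are fixed, meets $\Omega$ in an interval which is either empty or reaches up to $\Im x=r$. Let $\hat\Omega$ be the set of points to which $u$ can be analytically continued down a vertical segment starting in $\Omega$. This set is open, and the continuation is single valued on it. Fix $x_*$.

\textbf{Rescaled limits.} The functions $U_\lambda(\sigma,\xi)=\lambda^2u(\lambda\sigma,x_*+\lambda\xi)$ satisfy
\begin{equation}\label{eq:Rescaled}
\partial_\xi^2U_\lambda+U_\lambda^2=i\lambda\,\partial_\sigma U_\lambda .
\end{equation}
Put $\zeta=\xi-c\sigma$. Every compact subset of the half space $\Pi=\{\Im\zeta>0\}$ lies in the rescaled copy of $\Omega$ when $\lambda$ is small. On such a subset, Lemma \ref{lem:Universal} with radius $\frac12\lambda\Im\zeta$ gives $|U_\lambda|\leq160/(\Im\zeta)^2$ for small $\lambda$.

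By Montel's theorem, every sequence $\lambda\to0$ has a subsequence along which $U_\lambda$ converges locally uniformly on $\Pi$ to a limit $Q$. For fixed $\zeta$ the limit is a bounded entire function of $\sigma$, so it depends only on $\zeta$. It solves $Q''+Q^2=0$, and both $Q$ and $Q'$ tend to zero as $\Im\zeta\to\infty$. Hence $(Q')^2=-\frac23Q^3$, and
\[
Q=0\qquad\text{or}\qquad Q=-6/(\zeta-b)^2\quad\text{with }\Im b\leq0 .
\]

\textbf{Continuation below the half space.} Suppose that $U_\lambda\to Q$ on $\Pi$, and that the upward vertical ray from $(\sigma_0,\xi_0)$ avoids the pole of $Q$. We claim that a fixed neighborhood of $(\sigma_0,\xi_0)$ eventually lies in the rescaled copy of $\hat\Omega$, and that $U_\lambda\to Q$ there.

We use the Cauchy--Kovalevskaya theorem for $w_{xx}=iw_t-w^2$, with $x$ as the evolution variable. For every $M$ it provides $h>0$ with the following property: Cauchy data $(w,w_x)$ at $x=0$ which are holomorphic and bounded by $M$ for $|t|<1$ determine a unique holomorphic solution on $|t|,|x|<h$, and this solution is bounded by $M+1$.

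Take a vertical segment from a point of $\Pi$ down to $(\sigma_0,\xi_0)$, and let $M$ exceed the maximum of $|Q|+|Q'|$ on it. Suppose that the claim holds at a point $(\sigma_0,\xi_1)$ of the segment. By \eqref{eq:Rescaled}, the function $w(t,x)=U_\lambda(\sigma+\lambda t,\xi_1+x)$ solves the unscaled equation. Its Cauchy data are bounded by $M$ if $\sigma$ is near $\sigma_0$ and $\lambda$ is small. So $U_\lambda$ extends, with the bound $M+1$, to all $\sigma$ near $\sigma_0$ and $|\xi-\xi_1|<h$. By Vitali's theorem it converges to $Q$ on this set. Finitely many steps of length $h/2$ prove the claim.

If some limit $Q$ is different from $-6/\zeta^2$, the claim applies to $(\sigma_0,\xi_0)=(0,0)$, and so $(0,x_*)\in\hat\Omega$. Assume from now on that $(0,x_*)\notin\hat\Omega$. Then $U_\lambda\to-6/\zeta^2$ as $\lambda\to0$. The claim applies at every point of the compact set
\[
\{\sigma\leq0,\ \Im\xi\geq0,\ |\sigma|+|\xi|=1\}.
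\]
It follows that $\Gamma_\kappa\subseteq\hat\Omega$ for some $\kappa$, and that $z^2u\to-6$ on $\Gamma_\kappa$ as $\rho\to0$.

In particular, $(0,x)\in\hat\Omega$ for all real $x\neq x_*$ near $x_*$. The singular points thus form a closed discrete subset of $\T$. This set is finite, and it is not empty because $u$ blows up.

\textbf{Bounds on $F$, $G$ and $K$.} Choose the branch $\phi=z+o(\rho)$. All estimates below hold on some $\Gamma_\kappa$, and we decrease $\kappa$ finitely many times. We use three rules for a holomorphic function $f$.
\begin{enumerate}[(i)]
\item If $f=O(\rho^a)$, then $f_t,f_x=O(\rho^{a-1})$. The same is true with $o$ in place of $O$.
\item If $f_x=O(\rho^{-a})$, then $f=O(1)$ when $a<1$, and $f=O(\rho^{1-a})$ when $a>1$.
\item If $\phi f_x-(k+o(1))f=O(\rho^{-a})$ with $k\geq1$ and $a\geq0$, then $f=O(\rho^{-a})$.
\end{enumerate}
Rule (i) is Cauchy's estimate. For the other two, take $(t,x)\in\Gamma_{\kappa/4}$ and integrate along the segment $(t,x+iy)$, $0\leq y\leq\kappa/2$. Its upper end lies in a fixed compact subset of $\Gamma_\kappa$, and $|z+iy|$ is comparable to $\rho+y$. This proves (ii). In (iii), the propagator of the homogeneous equation from height $y$ down to height $0$ has modulus at most
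\[
\Big|\frac{z}{z+iy}\Big|^k\exp\Big(\theta\int_0^y\frac{dy'}{\rho+y'}\Big)\leq C\Big(\frac{\rho}{\rho+y}\Big)^{1/2},
\]
where $\theta\leq1/2$ if $\kappa$ is small. Therefore $|f|\leq C\rho^{1/2}\big(1+\int_0^\infty(\rho+y)^{-a-3/2}dy\big)\leq C\rho^{-a}$.

By (i) we have $\phi_t=-c+o(1)$ and $\phi F=\phi_x-1=o(1)$. Then \eqref{eq:phit} and (iii) give $F=O(1)$.

Next, $F_t=O(\rho^{-1})$ by (i), so \eqref{eq:Ft} and (iii) give $G=O(\rho^{-1})$. By \eqref{eq:Variables} this implies $F_x=O(1)$. Hence $F_{tx}=O(\rho^{-1})$, and (ii) with $a=5/4$ gives $F_t=O(\rho^{-1/4})$. Returning to \eqref{eq:Ft}, we get $G=O(\rho^{-1/4})$.

It follows that $G_t=O(\rho^{-5/4})$ and $R=O(\rho^{-1/4})$, so \eqref{eq:Gt} and (iii) give $K=O(\rho^{-5/4})$. By \eqref{eq:Variables} this implies $G_x=O(\rho^{-1/4})$. Rules (i) and (ii) now give $G=O(1)$ and $G_t=O(\rho^{-1/4})$. Returning to \eqref{eq:Gt}, we get $K=O(\rho^{-1/4})$.

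This proves \eqref{eq:ConeBounds}. Since $|x-x_*|^{-1/4}$ is locally square integrable, Definition \ref{def:Pole} is satisfied.
\end{proof}

Several poles may arrive at the same time, for example if $u_0$ has period $\pi$. We separate them by moving one pole slightly ahead of the others.

\begin{lemma}\label{lem:Separation}
Let $u$ be as in Proposition \ref{prop:Poles}. For small $h>0$, the function $u(-h)$ is a limit in $C^\infty$ of smooth data in $\cP$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n$ be the blowup points, and put $z_j=x-x_j-ct$ and $\rho_j=|t|+|x-x_j|$. Let $\eps=\eps_0/(3+|c|)$. Choose a frame of small intervals centered at the $x_j$, with all $c_j=c$. Let $\chi_1\in C^\infty$ equal $1$ on $I_1$ and $0$ on the other intervals, with $0\leq\chi_1\leq1$. For complex $\mu$ with $|\mu|<\kappa h$, let $u^\mu$ be the solution with
\[
u^\mu(-h,x)=u(-h,x+\mu\chi_1(x)).
\]
Take the intervals and $\kappa\leq\eps_0/4$ sufficiently small. By Proposition \ref{prop:Poles}, these data satisfy the hypotheses of Proposition \ref{prop:Apriori}, with a constant $M$ independent of $\mu$ and of small $h$. We take $h<\eta$. The constants $C$ below do not depend on $h$, $\mu$ or $k$.

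Let $h_k=2^{-k}h$. Whenever $u^\mu$ exists at time $-h_k$, define
\[
a_{j,k}(\mu)=\phi^\mu(-h_k,x_j)+h_k\,\phi^\mu_t(-h_k,x_j).
\]
This is a holomorphic function of $\mu$. The H\"older bound on $\phi_t^\mu$ and the bound $D\leq2\eps$ give, within the lifespan,
\begin{gather}
|a_{j,k}(0)|\leq Ch_k^{5/4},\qquad|a_{j,k+1}(\mu)-a_{j,k}(\mu)|\leq Ch_k^{5/4},\label{eq:Increment}\\
|\phi^\mu-z_j-a_{j,k}(\mu)|\leq2\eps\rho_j+Ch_k^{5/4}\qquad\text{for }-h_k\leq t\leq0,\ x\in I_j.\label{eq:Affine}
\end{gather}

We prove by induction that, for $|\mu|<\kappa h_k$, the solution exists at time $-h_k$ and
\begin{equation}\label{eq:Induction}
|a_{j,k}(\mu)-a_{j,k}(0)-\delta_{j1}\mu|\leq\theta_k|\mu|,\qquad\theta_k=Ch+\frac{C}{\kappa}\sum_{l<k}h_l^{1/4}.
\end{equation}
Here $\delta_{j1}$ is the Kronecker delta, and $h$ is so small that $\theta_k\leq\eps$ for all $k$. For $k=0$ and $j\geq2$ the left side vanishes. For $k=0$ and $j=1$ we have $a_{1,0}'(\mu)=(\phi_x+h\phi_{tx})(-h,x_1+\mu)=1+O(h)$, since $\phi_x-1=O(\rho)$ and $\phi_{tx}=O(1)$ by \eqref{eq:ConeBounds}.

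Assume \eqref{eq:Induction} for $k$. For $|\mu|<\kappa h_k$ and $-h_k\leq t\leq-h_{k+1}$, it follows from \eqref{eq:eps0} and \eqref{eq:Affine} that
\[
|\phi^\mu|\geq(\eps_0-2\kappa-Ch^{1/4})h_k>0 .
\]
Hence the solution exists at time $-h_{k+1}$. The function $a_{j,k+1}-a_{j,k}$ is thus holomorphic on $|\mu|<\kappa h_k$, and it is bounded as in \eqref{eq:Increment}. The Schwarz lemma gives \eqref{eq:Induction} for $k+1$.

Now take $d=\kappa h_k/(2|c|)$ and $\mu=-cd$. Note that $d\leq h_k/32$. If $k$ is large, \eqref{eq:Increment}--\eqref{eq:Induction} give
\[
|\phi^\mu-z_j-\delta_{j1}\mu|\leq2\eps(\rho_j+|c|d)\qquad\text{for }-h_k\leq t\leq0,\ x\in I_j,
\]
within the lifespan. The function $z_1+\mu$ vanishes at $(-d,x_1)$. On the boundary of the square of side $d$ centered there,
\[
|z_1+\mu|\geq2\eps_0d>2\eps(2+|c|)d\geq2\eps(\rho_1+|c|d).
\]
By the winding number argument, $u^\mu$ blows up no later than time $-d/2$. For $j\geq2$ and $-h_k\leq t\leq-d/2$ we have $d\leq2\rho_j$, and so $|\phi^\mu|\geq(4\eps_0-2\eps(1+2|c|))\rho_j$, which is bounded away from zero.

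By Proposition \ref{prop:Apriori}, $u^\mu$ has a pole blowup at exactly one point. As $k\to\infty$ we have $\mu\to0$, and $u^\mu(-h)\to u(-h)$ in $C^\infty$.
\end{proof}

The backward flow is continuous in $C^\infty$, and $\cP$ is invariant under reflection. Combining the last three results therefore gives the following.

\begin{corollary}\label{cor:Analytic}
Let $u_0$ be nonconstant and space-time analytic, with $T(u_0)<T_1$. Then there are arbitrarily small $(s,y)$ for which the data $u(is,\cdot+iy)$ has a pole blowup before time $T_1$. Moreover, $u_0$ is a limit in $C^\infty$ of smooth data in $\cP$ with lifespan less than $T_1$.
\end{corollary}

\section{Solutions with smooth initial data}\label{sec:Smooth}

Since the lifespan is only lower semicontinuous, it is not obvious that a smooth blowup solution can be approximated by analytic ones which also blow up. We show that it can, by combining Lemma \ref{lem:Universal} with the holomorphic dependence on the data. Let $X$ denote the space of all functions, of those supported on non-negative Fourier modes, or of those supported on strictly positive modes. All of the constructions below preserve $X$.

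\begin{proposition}\label{prop:Normal}
Let $u_0\in C^\infty\cap X$, $m\geq3$, $r>0$ and $0<T_1\leq\infty$. Suppose that $T(w)\geq T_1$ for every nonconstant, space-time analytic $w\in X$ with $\|w-u_0\|_{H^m}<r$. Then $T(u_0)\geq T_1$. If $T_1=\infty$ and $X$ is the whole space, then alternative (b) of Theorem \ref{thm:Dichotomy} holds.
\end{proposition}

\begin{proof}
Let $B$ be the ball of radius $r/4$ about $u_0$ in $H^m\cap X$. We divide the proof into three parts.

\textbf{Heat smoothing.} For $w\in B$ and $\Im t\geq0$, consider the integral equation
\[
v(t)=e^{-it\partial_x^2}w-it\int_0^1e^{-i(1-\theta)t\partial_x^2}\,v(\theta t)^2\,d\theta .
\]
As in \cite{FT89}, we use the norm $\sup_t\|e^{\sqrt{\Im t}\,|\partial_x|}v(t)\|_{H^m}$. The weighted norms are algebra norms with a uniform constant. Since $\sqrt s-\sqrt{\theta s}\leq\sqrt{(1-\theta)s}$, we also have
\[
(\sqrt s-\sqrt{\theta s})|n|-(1-\theta)sn^2\leq1/4 .
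\]
The equation can therefore be solved by contraction on a half disc $|t|\leq\delta$, $\Im t\geq0$, with $\delta$ independent of $w$. The solution is holomorphic in $(t,x,w)$ for $|t|<\delta$ and $(\Im x)^2<\Im t$.

Write $\Psi_s(w)=v(is)$. This is the flow of the heat equation $w_s=w_{xx}+w^2$. For $|y|<\sqrt s$, the same multiplier bound gives
\[
\|\Psi_s(w)(\cdot+iy)-u_0\|_{H^m}\leq e^{1/4}\|w-u_0\|_{H^m}+o(1)\qquad\text{as }s\to0,
\]
uniformly in $w$ and $y$. After decreasing $\delta$, the right side is less than $r$ for $0<s<\delta$.

\textbf{A bound for smoothed data.} The functions $\Psi_s(w)(\cdot+iy)$ are space-time analytic. If $w$ is nonconstant then so are they, by the identity theorem. By hypothesis their lifespans are then at least $T_1$. As in \eqref{eq:Extension}, the solution $v$ extends holomorphically to
\[
-\delta/2<\Re t<T_1,\qquad(\Im x)^2<\Im t<\delta/2 .
\]
Fix a small $s_1\leq\delta/4$. For $0<s\leq s_1$ and real $t$ with $0\leq t\leq T_1-s_1$, apply Lemma \ref{lem:Universal} with radius $\sqrt s/4$ at the points $(t+is,x)$ with $|\Im x|\leq\sqrt s/4$. Together with Cauchy's estimates in $x$, this gives
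\begin{equation}\label{eq:Smoothed}
\|\Phi_t\Psi_s(w)\|_{C^k}\leq C_k\,s^{-1-k/2}.
\end{equation}
The constant $C_k$ depends only on $k$. By continuity of the flow and \eqref{eq:H1}, existence and the bound \eqref{eq:Smoothed} extend to constant $w\in B$. Thus $\Phi_t\Psi_s:B\to C^k$ is a bounded holomorphic map. By Cauchy's estimate, its derivative is $O(s^{-1-k/2})$ on the concentric ball of half the radius, uniformly in $t$.

\textbf{Removing the smoothing.} We compensate for $\Psi_s$ by an approximate backward heat flow. Fix an integer $N\geq1+k/2$, and let $m'=m+2N+2$. For $v_0\in H^{m'}\cap X$ define
\[
p_0=v_0,\qquad(l+1)p_{l+1}=-\partial_x^2p_l-\sum_{a+b=l}p_ap_b,\qquad q(s)=\sum_{l=0}^Ns^lp_l .
\]
Let $v_0$ range over a small ball $B'$ about $u_0$ in $H^{m'}\cap X$. If $s_1$ is small, then $q(s)$ lies in the half-size ball of $B$ for $s\leq s_1$. By construction,
\[
e(s):=\partial_sq+\partial_x^2q+q^2=O(s^N)\quad\text{in }H^m .
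\]
The semigroup property gives $\partial_s\Psi_s(w)=D\Psi_s(w)(w_{xx}+w^2)$ for $w\in H^{m+2}$. Therefore
\[
\Big\|\frac{d}{ds}\Phi_t\Psi_s(q(s))\Big\|_{C^k}=\big\|D(\Phi_t\Psi_s)(q(s))\,e(s)\big\|_{C^k}\leq Cs^{N-1-k/2}\leq C .
\]
As $s\to0$, we have $\Psi_s(q(s))\to v_0$ in $H^m$. We integrate over $0<s<s_1$ and use \eqref{eq:Smoothed} at $s=s_1$. This gives $\|\Phi_t(v_0)\|_{C^k}\leq C$ whenever $t<T(v_0)$ and $t\leq T_1-s_1$, with $C$ independent of $t$ and of $v_0\in B'$.

By \eqref{eq:H1} we conclude that $T(v_0)\geq T_1-s_1$. Since $s_1$ is arbitrarily small, $T(u_0)\geq T_1$. If $T_1=\infty$, the holomorphic maps $\Phi_t:B'\to C^k$ are bounded uniformly in $t\geq0$. By Cauchy's estimate they are uniformly Lipschitz on a smaller ball. This is alternative (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Blowup} (b) and (c)]
Let $u_0$ be smooth with $T(u_0)<T_1$. By Proposition \ref{prop:Normal}, every $H^m$ ball about $u_0$ contains nonconstant, space-time analytic data with lifespan less than $T_1$. By Corollary \ref{cor:Analytic}, it then contains smooth data in $\cP$ with lifespan less than $T_1$. Let $m\to\infty$, let the radius tend to zero, and let $T_1\downarrow T(u_0)$. Since the lifespan is lower semicontinuous, this proves (b).

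For (c), note that $H^s$ and $A_s$ embed continuously in $H^3$. For each $n$ the set $\{T\leq n\}\setminus\cP$ is therefore closed. If it had an interior point it would have a smooth one, contradicting (b). So each of these countably many sets is nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dichotomy}]
The alternatives exclude each other, since data in $\cP$ blow up. If (a) fails, then some $H^m$ ball about $u_0$ contains no smooth element of $\cP$. By Corollary \ref{cor:Analytic}, all nonconstant space-time analytic data in this ball have infinite lifespan. Proposition \ref{prop:Normal} gives (b). The data which neither belong to $\cP$ nor satisfy (b) form the boundary of the open set $\cP\cap C^\infty$ in $C^\infty$, and this boundary is closed and nowhere dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Integrable}]
For (a), apply Proposition \ref{prop:Normal} with the corresponding subspace $X$, and then the first statement of Corollary \ref{cor:Analytic}. The translates $u(is,\cdot+iy)$ remain in $X$ by analytic continuation. Hence data with a pole blowup are dense among the smooth blowup data in $X$. By Proposition \ref{prop:Open}, each of them has a neighborhood in $H^3$ consisting of data with a pole blowup.

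For (b), approximate $u_0$ in $A_s$ by $w+i\delta$, where $w$ is a trigonometric polynomial with strictly positive modes and $\delta>0$ is small. As observed in \cite{Jaq21}, the zeroth Fourier mode of such a solution satisfies $i\dot a_0=a_0^2$. Thus $a_0=i\delta/(1-\delta t)$, and the solution blows up. Theorem \ref{thm:Blowup}(b) applies to $w+i\delta$.
\end{proof}

We do not know whether every solution satisfying alternative (b) of Theorem \ref{thm:Dichotomy} decays to zero. It would also be interesting to treat the nonlinearity $u^p$ for other $p$, and tori of higher dimension. The chain \eqref{eq:Variables} has length $(p+1)/(p-1)$, which is an integer only for $p=2$ and $p=3$, so larger powers will need a different proof of stability.

\end{document}
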